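\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\id{\operatorname{id}}
\def\Int{\operatorname{int}}
\def\eps{\varepsilon}

\begin{document}

\title{Dense copies of $\C^n$ in rationally connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every rationally connected projective manifold of dimension $n$, and hence every Fano manifold, has a dense open subset biholomorphic to $\C^n$. The manifold need not be rational. Conversely, a projective manifold containing a copy of $\C^n$ is uniruled. Thus a smooth hypersurface of degree $d$ in $\P^{n+1}$ contains a copy of $\C^n$ if and only if $d\le n+1$.

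The construction also gives copies of $\C^n$ in every neighborhood of a rational curve with ample normal bundle, and in the complement of every smooth hypersurface of degree at most $n$ in $\P^n$, $n\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Which complex manifolds can be mapped holomorphically onto a dense subset of a given connected complex manifold $Y$? The disc always can, by a theorem of Winkelmann \cite{Win}. Forn{\ae}ss and Stout \cite{FS} found in every $Y$ a dense open subset biholomorphic to a polydisc. Kusakabe \cite{Kus} extended Winkelmann's theorem to the spaces of holomorphic maps from bounded convex domains to $Y$. He also showed that replacing the disc by $\C$ in this extension characterizes Oka manifolds. We consider the corresponding question for injective maps: when can the polydisc of Forn{\ae}ss and Stout be replaced by $\C^n$?

\begin{defn}
A {\it copy of $\C^n$} in an $n$-dimensional complex manifold is an open subset biholomorphic to $\C^n$.
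\end{defn}

Much is now known when injectivity is not required. Campana and Winkelmann \cite{CW} constructed dense entire curves in rationally connected manifolds. An, Du, Guo, Wang and Xie \cite{ADGWX} proved that a manifold which is dominable by $\C^n$ at every point is Oka. Rationally connected projective manifolds are Oka (see \cite{DGX}, which treats families of them), and so are K3 surfaces \cite{OAI}.

The Oka property does not produce copies of $\C^n$. Indeed, K3 surfaces and compact complex tori contain none, because they have a holomorphic volume form of finite mass. The usual sources of copies are algebraic charts and large groups of automorphisms, which give Fatou--Bieberbach domains (see \cite{RR,FK}). A smooth quartic threefold has neither, since its group of birational automorphisms is finite \cite{IM}. Our main result, proved in Section \ref{sec:dense}, shows that neither is needed.

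\begin{thm}\label{thm:main}
Every rationally connected projective manifold $Y$ of dimension $n$ contains a dense copy of $\C^n$. If $n\ge3$, this copy can be chosen to contain any given finite subset of $Y$.
\end{thm}

For $n\le2$ such a manifold is rational and the statement is classical. In higher dimensions the theorem applies to all Fano manifolds \cite{Cam,KMM}, including the irrational cubic and quartic threefolds \cite{ClG,IM}. To our knowledge, even the existence of one copy of $\C^3$ in these threefolds is new.

A volume argument gives a restriction in the opposite direction: a projective manifold containing a copy of $\C^n$ is uniruled (Proposition \ref{prop:uniruled}). This settles our question for a large class of manifolds.

\begin{cor}\label{cor:fano}
Let $Y$ be a projective manifold of dimension $n$ which has Picard number one or is a complete intersection in a projective space. The following are equivalent:
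\begin{enumerate}
\item $Y$ is Fano.
\item $Y$ contains a dense copy of $\C^n$.
\item $Y$ contains a copy of $\C^n$.
\end{enumerate}
For a smooth hypersurface of degree $d$ in $\P^{n+1}$, they hold exactly when $d\le n+1$.
\end{cor}

The first step toward Theorem \ref{thm:main} is the following local result, proved in Section \ref{sec:local}. It requires no algebraic structure.

\begin{thm}\label{thm:local}
Let $\Gamma$ be an embedded rational curve with ample normal bundle in a complex manifold of dimension $n\ge2$, and let $S\subsetneq\Gamma$ be compact. Then every neighborhood of $\Gamma$ contains a copy of $\C^n$ which contains $S$.
\end{thm}

For example, twistor lines have normal bundle $\cO(1)^{\oplus2}$ \cite{AHS}, so the twistor space of any self-dual four-manifold is covered by copies of $\C^3$.

Since the work of Rosay and Rudin \cite{RR}, it has been asked which hypersurfaces a Fatou--Bieberbach domain can avoid. In Section \ref{sec:log} we apply our construction to this problem.

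\begin{thm}\label{thm:log}
Let $Y$ be a projective manifold of dimension $n\ge3$ and $D\subset Y$ a smooth rationally connected hypersurface with ample normal bundle. Then $Y\setminus D$ contains a copy of $\C^n$. In particular, so does the complement of any smooth hypersurface of degree at most $n$ in $\P^n$.
\end{thm}

The proofs use injective maps $\C\times P\to Y$, with $P$ a polydisc, which tend to a single point at infinity and have a model there. We call them flared tubes. A shear of high degree, followed by a gluing, exchanges the unbounded coordinate of a flared tube with a bounded one. Iterating this gives a copy of $\C^n$. To make the copy dense, we move the point at infinity along rational curves which avoid the part already built. The main difficulty is that this part fills more and more of $Y$, so such curves cannot be obtained by general position.

Several ingredients come from earlier work. Shears of high degree are the standard means of controlling the shape of Fatou--Bieberbach domains \cite{RR,Ste,BH}. Thin Fatou--Bieberbach domains are used in \cite{ADGWX}, following \cite{OAI}, to construct entire maps without regard to injectivity. Lemma \ref{lem:glue} is an elementary relative of Kodaira's deformation theorem \cite{Kod} and of Forstneri\v{c}'s splitting lemma for biholomorphic maps \cite{For}. The insertion of poles in Lemma \ref{lem:lift} is in the spirit of the smoothing of combs \cite{Kol} and of Gournay's Runge theorem \cite{Gou}.

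We close the introduction with conventions and standard facts.

\begin{rem}\label{rem:facts}
(1) We use the maximum norm $|\cdot|$, and all polydiscs are centered at the origin. The {\it degrees} of a vector bundle $\bigoplus\cO(a_i)$ on $\P^1$ are the integers $a_i$.

\noindent
(2) In a rationally connected projective manifold $Y$, every finite set lies in the image of a map $f:\P^1\to Y$ with $f^*T_Y$ ample \cite[IV.3.9]{Kol}. Composing $f$ with a branched cover of $\P^1$ makes the degrees of $f^*T_Y$ as large as we wish.

\noindent
(3) Let $Y$ be a projective manifold of dimension at least three. Suppose that $f:\P^1\to Y$ is injective on a finite set $B$ and that the degrees of $f^*T_Y$ are at least $\#B+1$. Then a general small deformation of $f$ with the same restriction to $B$ is an embedding. It meets a given curve only at points of $B$, and is not tangent to it there (see \cite[II.3.7 and II.3.14]{Kol}).

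\noindent
(4) Let $Y$ be a projective manifold. For almost every $(y_1,y_2,y_3)\in Y^3$, every $f:\P^1\to Y$ passing through these three points has all degrees of $f^*T_Y$ at least two. To see this, divide $\operatorname{Hom}(\P^1,Y)$ into countably many smooth strata and apply Sard's theorem to evaluation at $0,1,\infty$. Over a regular value, the map $H^0(f^*T_Y)\to\bigoplus T_{y_i}Y$ is surjective.
\end{rem}

\section{Flared tubes: Proof of Theorem \ref{thm:local}}\label{sec:local}

Let $Y$ be a complex manifold of dimension $n\ge2$. We write points of $\C^n$ as $(t,s)$, where $s=(s_1,s'')=(s_1,\dots,s_{n-1})$. For $A,M\ge1$ put
\[
N(A,M)=\{(t,s)\in\C^n:|t|>A(1+|s|)^M\}.
\]

\begin{defn}
Let $W\subset Y$ be open, $q\in Y\setminus W$, and $P\subset\C^{n-1}$ a polydisc. An injective holomorphic map $F:\C\times P\to W$ is a {\it flared tube} in $W$ with {\it tip} $q$ if there are an injective holomorphic map $\chi:N(A,M)\to W$, called its {\it model}, and a holomorphic map $\theta:\{|t|>T\}\times P\to N(A,M)$ such that
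\begin{enumerate}
\item $\chi(t,s)\to q$ as $t\to\infty$, uniformly in $N(A,M)$, and
\item $F=\chi\circ\theta$ and $\theta=\id+O(1/t)$ on $\{|t|>T\}\times P$.
\end{enumerate}
The tube is {\it pointed} if, in local coordinates centered at $q$,
\[
\chi(t,s)=t^{-m}(v+o(1))\qquad(t\to\infty)
\]
uniformly in $N(A,M)$, for some integer $m\ge1$ and some vector $v\ne0$. The line $\C v\subset T_qY$ is then its {\it direction}.
\end{defn}

We also allow the coordinates of $\C^n$ to be permuted, and call the unbounded one the {\it axis}. If $P_1\Subset P$, then $F(\C\times\overline P_1)\cup\{q\}$ is compact. We may shrink $P$, and we may precompose $F$ with a polynomial automorphism in the variables $s$ which maps some polydisc into $P$. These operations preserve flared tubes, their tips and their directions, after $A,M,T$ are increased.

We need three lemmas: one to glue, one to start the construction, and one to change the axis.

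\begin{lem}\label{lem:glue}
Let $0<r<r_1<r_2<r'$, and let $Q'\Subset Q\subset\C^{n-1}$ be polydiscs. Let
\[
G_j:\{|u|<r'\}\times Q\to Y,\qquad X_j:\{|u|>r\}\times Q\to Y
\]
be sequences of injective holomorphic maps such that
\begin{enumerate}
\item[(i)] $G_j$ maps each compact subset of $\{r<|u|<r'\}\times Q$ into the image of $X_j$ for large $j$, and
\item[(ii)] $\sup\{|x-x'|:G_j(x)=X_j(x')\}\to0$.
\end{enumerate}
Then for large $j$ there is an injective holomorphic map $F_j:\C\times Q'\to Y$ with
\[
F_j=G_j\circ\alpha_j\ \text{ for }|u|<r_2,\qquad F_j=X_j\circ\beta_j\ \text{ for }|u|>r_1,
\]
where $\alpha_j,\beta_j$ are holomorphic, $\sup|\alpha_j-\id|\to0$ and $\sup|u|\,|\beta_j-\id|\to0$. If $G_j(u,0)=X_j(u,0)$ for $r<|u|<r'$, then $\alpha_j$ and $\beta_j$ fix the points $(u,0)$.
\end{lem}

\begin{proof}
Write $X_j^{-1}\circ G_j=\id+g_j$. Then $g_j\to0$, with all derivatives, on compact subsets of the overlap. Choose $Q'\Subset Q''\Subset Q$. The Laurent expansion in $u$ splits a bounded holomorphic map $g$ on $\{r_1<|u|<r_2\}\times Q''$ as $\Pi_+g+\Pi_-g$. Here $\Pi_+g$ extends to $|u|<r_2$, while $\Pi_-g$ extends to $|u|>r_1$ and vanishes at $u=\infty$. Both operators are bounded in the supremum norm.

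For large $j$, the map $a\mapsto-\Pi_+[g_j\circ(\id+a)]$ is a contraction of a fixed small ball in the space of bounded holomorphic maps $\{|u|<r_2\}\times Q''\to\C^n$. Its fixed point $a_j$ tends to zero. Put
\[
\alpha_j=\id+a_j,\qquad\beta_j=\id+\Pi_-[g_j\circ\alpha_j].
\]
Then $(\id+g_j)\circ\alpha_j=\beta_j$, so the two formulas define $F_j$ on $\C\times Q''$. The estimate for $\beta_j$ follows from the Schwarz lemma in $1/u$. If $g_j$ vanishes at the points $(u,0)$, the contraction preserves the maps which vanish there. This gives the last assertion.

Suppose that $F_j(x)=F_j(x')$ with $x,x'\in\C\times Q'$. By (ii) and the injectivity of $G_j$ and $X_j$, the distance $|x-x'|$ is bounded by a sequence tending to zero. Hence $x$ and $x'$ lie in a small ball on which one of the two formulas holds. By Cauchy's estimates, the corresponding map $\alpha_j$ or $\beta_j$ is injective on this ball for large $j$. Thus $x=x'$.
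\end{proof}

\begin{lem}\label{lem:start}
Let $\Gamma\subset Y$ be an embedded rational curve with ample normal bundle, $U$ a neighborhood of $\Gamma$, and $q\in\Gamma$. There is a flared tube $\Theta$ in $U\setminus\{q\}$ with tip $q$ such that $\Theta(\C\times\{0\})=\Gamma\setminus\{q\}$ and, in local coordinates centered at $q$,
\begin{equation}\label{eq:cone}
\Theta(t,s)=t^{-1}\bigl(v+O(|s|)+O(1/|t|)\bigr),\qquad 0\ne v\in T_q\Gamma.
\end{equation}
If the degrees of the normal bundle are at least two, then $\Theta$ is pointed with direction $T_q\Gamma$.
\end{lem}

\begin{proof}
Let $t$ be an affine coordinate on $\Gamma\setminus\{q\}$. After rescaling $t$, there is a chart $\Phi_\infty:\{|\tau|<1\}\times B\to U$, with $B\subset\C^{n-1}$ a polydisc, such that $\Phi_\infty(\tau,0)$ is the point $t=1/\tau$ of $\Gamma$. Let $a_i\ge1$ be the degrees of the normal bundle, and write $t^{-a}$ for the diagonal matrix with entries $t^{-a_i}$. We choose $\Phi_\infty$ so that its normal frame is adapted to a splitting of this bundle. The tubular neighborhood theorem for the Stein submanifold $\Gamma\setminus\{q\}$ \cite[\S3.3]{For} then gives, after shrinking $B$, an open embedding $\Phi_0:\{|t|<4\}\times B\to U\setminus\{q\}$ such that $\Phi_0(t,0)$ is the point $t$ of $\Gamma$ and
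\begin{equation}\label{eq:trans}
\Phi_\infty^{-1}\circ\Phi_0(t,y)=\bigl(1/t+O(|y|),\ t^{-a}y+O(|y|^2)\bigr)
\end{equation}
near $2\le|t|\le3$. For $|s|<1$ and small $\eps>0$, put
\[
G_\eps(t,s)=\Phi_0(t,\eps s)\quad(|t|<3),\qquad
X_\eps(t,s)=\Phi_\infty(1/t,\eps t^{-a}s)\quad(|t|>2).
\]
If $G_\eps(t,s)=X_\eps(t',s')$, then $t'$ is close to $t$ because $\Gamma$ is embedded. Hence \eqref{eq:trans} gives $(t',s')=(t,s)+O(\eps)$. It also gives condition (i) of Lemma \ref{lem:glue}. Let $\Theta$ be the map provided by that lemma for a small $\eps$.

For large $A$, the formula for $X_\eps$ defines an injective map $\chi$ on $N(A,2)$. It tends to $q$ because $|t^{-a}s|\le|s|/|t|\to0$. Thus $\chi$ is a model for $\Theta$, with $\theta=\beta$. The remaining assertions follow from the same formula.
\end{proof}

\begin{lem}\label{lem:exchange}
Let $F:\C\times P\to W$ be a flared tube with tip $q$ and model $\chi$, where $P=\{|s_1|<r\}\times P''$. Let $K\subset\C\times P$ be a closed polydisc. Fix $L$ so large that $\chi$ is defined on
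\[
R_L=\{(t,s_1,s''):s''\in P'',\ |t|\ge L(1+|s_1|)^L\}.
\]
There are flared tubes $F'$ in $W$ with tip $q$ and axis $s_1$, defined near $K$ and arbitrarily close to $F$ on $K$, such that
\begin{enumerate}
\item the image of $F'$ lies in $F(\C\times P)\cup\chi(R_L)$,
\item for large $|s_1|$ we have $F'(t,s)=\chi(\tilde t,\tilde s)$, with $(\tilde t,\tilde s)\in R_L$ and $|\tilde s_1-s_1|\le1$, and
\item if $F$ is pointed, then $F'$ is pointed with the same direction.
\end{enumerate}
\end{lem}

\begin{proof}
Rescaling $s_1$ and increasing $L$, we may assume that $r>1$ and that $|s_1|<1$ on $K$. Choose $1<\lambda_0<\lambda<\lambda'<r$. We use coordinates $x=(u,c,s'')$ on the new tube, where $u$ corresponds to $s_1$ and $c$ corresponds to $t$. Choose a polydisc $Q\Subset\C\times P''$ containing the projection of $K$ to the variables $(t,s'')$.

The $s_1$-component of $\theta$ has the form $s_1+b(s)/t+O(t^{-2})$, with $b$ holomorphic on $P$. For a large integer $d$, let $b_d$ be the Taylor polynomial of $b$ of degree $\lfloor d/2\rfloor$. On compact subsets of $P$ it converges to $b$ exponentially fast. Define the injective maps
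\[
S_d(x)=(c+u^d,u,s''),\qquad
\widetilde S_d(x)=\Bigl(c+u^d-\frac{d\,b_d(u,s'')}{u},\ u,\ s''\Bigr)\quad(u\ne0).
\]
The polynomials $b_d$ are uniformly bounded for $|u|\le1$ and $(c,s'')\in Q$. By the maximum principle, $|b_d(u,s'')|\le C|u|^{d/2}$ for $|u|\ge1$, with $C$ independent of $d$. Thus the first component of $\widetilde S_d$ has modulus at least $|u|^d/2$ on $\{|u|\ge\lambda_0\}\times Q$ for large $d$. In particular, $\widetilde S_d$ maps this set into $R_L$. Put
\[
G_d=F\circ S_d\ \text{ on }\{|u|<\lambda'\}\times Q,\qquad
X_d=\chi\circ\widetilde S_d\ \text{ on }\{|u|>\lambda\}\times Q.
\]

We claim that $\gamma_d=\widetilde S_d^{-1}\circ\theta\circ S_d$ tends uniformly to the identity on $\{\lambda_0\le|u|\le\lambda'\}\times Q$. On this set $t=c+u^d$ satisfies $|t|\ge\lambda_0^d/2$ and $u^d/t=1+O(1/t)$. Write $s=(u,s'')$ and $\theta(t,s)=(\hat t,\hat s)$, and put $\hat u=\hat s_1$. Then $(\hat t,\hat s)=(t,s)+O(1/t)$ and
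\[
\hat u^d=u^d\Bigl(1+\frac{b(s)}{ut}+O(t^{-2})\Bigr)^d=u^d+\frac{d\,b(s)}u+O(d^2/|t|).
\]
Hence the $c$-component of $\gamma_d(x)$ is
\[
\hat t-\hat u^d+\frac{d\,b_d(\hat s)}{\hat u}
=c+d\Bigl(\frac{b_d(\hat s)}{\hat u}-\frac{b(s)}u\Bigr)+O(d^2/|t|)=c+o(1).
\]
This proves the claim, and with it condition (i) of Lemma \ref{lem:glue}.

To check (ii), suppose that $G_d(x)=X_d(x')$. The maps $X_d$ tend uniformly to $q$, which is not in the image of $F$. Hence the first component of $S_d(x)$ tends to infinity, uniformly over all such pairs. The injectivity of $\chi$ now gives $\theta(S_d(x))=\widetilde S_d(x')$. It follows that the $u$-coordinates of $x$ and $x'$ differ by $o(1)$. So $|u|\ge\lambda_0$ at $x$, and $x'=\gamma_d(x)=x+o(1)$.

Let $F'$ be the glued map, where $Q'\Subset Q$ still contains the projection of $K$. On $K$ it equals $F\circ S_d\circ\alpha_d$, which tends to $F$ because $|u|<1$ there. Assertions (1) and (2) follow from the construction.

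Finally, fix a large $d>M$. On the set $\{|u|>A'(1+|(c,s'')|)^2\}$, the first component of $\widetilde S_d$ is $u^d(1+o(1))$ as $u\to\infty$, and the other components have modulus at most $|u|$. For large $A'$, the map $\chi\circ\widetilde S_d$ is therefore defined on this set. It is a model for $F'$, with $\beta_d$ in the role of $\theta$. If $F$ is pointed, this model equals $u^{-dm}(v+o(1))$, which proves (3).
\end{proof}

We say that $F$ {\it can be approximated} by tubes of some class if, for each closed polydisc $K$ in its domain, there are tubes of that class defined near $K$ and arbitrarily close to $F$ on $K$.

\begin{cor}\label{cor:enlarge}
A flared tube in $W$ can be approximated by flared tubes in $W$ whose domains contain any prescribed polydisc.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:exchange} repeatedly, so that each coordinate serves as the axis in turn. Before each application, enlarge $K$ in the direction of the current axis.
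\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $U$ be the given neighborhood. Choose $q\in\Gamma\setminus S$ and give $W=U\setminus\{q\}$ a complete Riemannian metric. Let $F_0$ be the tube of Lemma \ref{lem:start}, and choose a closed polydisc $K_0$ with $S\subset F_0(\Int K_0)$. By Corollary \ref{cor:enlarge}, we can choose inductively closed polydiscs $K_0\subset K_1\subset\cdots$ whose interiors exhaust $\C^n$, and flared tubes $F_k$ in $W$ defined near $K_k$, with $F_{k+1}$ as close to $F_k$ on $K_k$ as we wish.

If the errors are small enough, then $F_k$ converges locally uniformly to a holomorphic map $F:\C^n\to W$ such that $dF_0$ and $dF$ are both invertible at the origin, and $S\subset F(K_0)$. By Hurwitz's theorem, a nondegenerate limit of injective equidimensional holomorphic maps is injective. Thus $F(\C^n)$ is the required copy.
\end{proof}

\section{Moving the tip: Proof of Theorem \ref{thm:main}}\label{sec:dense}

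In this section $Y$ is a rationally connected projective manifold of dimension $n\ge3$. A tube with tip $q$ is regarded as a tube in $Y\setminus\{q\}$.

\begin{defn}
An {\it exit} for a pointed tube is an embedded rational curve with ample normal bundle which passes through the tip, is not tangent to the direction there, and is disjoint from the image of the tube. A pointed tube which has an exit is called {\it good}.
\end{defn}

Let $\Gamma$ be an exit for $F$. For large $L$, the set $\chi(R_L)$ in Lemma \ref{lem:exchange} lies close to the tip, in a narrow cone around the direction. It is therefore disjoint from $\Gamma$, and $\Gamma$ is also an exit for $F'$. In particular, Corollary \ref{cor:enlarge} holds for good tubes. Theorem \ref{thm:main} will follow from this and the next proposition.

\begin{prop}\label{prop:reach}
Let $V\subset Y$ be open and nonempty. Every good tube can be approximated by good tubes whose images meet $V$.
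\end{prop}

\subsection{Following an exit}

We first record three elementary facts.

\begin{lem}\label{lem:avoid}
Let $\Gamma$ be an embedded rational curve with ample normal bundle $\cN$. Let $q'\in\Gamma$, and let $\Theta(z,w)$ be the tube around $\Gamma$ with tip $q'$ given by Lemma \ref{lem:start}.
\begin{enumerate}
\item Suppose that $f:\P^1\to Y$ satisfies $f^{-1}(\Gamma)=\{\xi_0\}$, $f(\xi_0)=q'$ and $f'(\xi_0)\notin T_{q'}\Gamma$. Then $f$ misses $\Theta(\C\times\{|w|\le\delta\})$ for small $\delta>0$.
\item A general section $\nu$ of $\cN$ vanishing at $q'$ is the initial velocity of a holomorphic family $\Gamma_\eta$ of embedded rational curves through $q'$, with $\Gamma_0=\Gamma$. For small $\eta\ne0$, the curve $\Gamma_\eta$ has ample normal bundle, meets $\Gamma$ only at $q'$, and is not tangent to it there.
\item Let $F$ be a pointed tube on $\C\times P$ with tip $q'$, and put $Z=F(\C\times\overline P_1)\cup\{q'\}$ with $P_1\Subset P$. Let $f$ be holomorphic near a compact set $X\subset\P^1$, and let $\xi_0\in\Int X$. Suppose that $f(\xi_0)=q'$, that $f'(\xi_0)$ is not in the direction of $F$, and that $f(X\setminus\{\xi_0\})\cap Z=\emptyset$. Then the same holds for every holomorphic map close to $f$ with the same value at $\xi_0$.
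\end{enumerate}
\end{lem}

\begin{proof}
In (1) and (3), the curve and the tube lie near $q'$ in narrow cones around two different lines; for (1) this follows from \eqref{eq:cone}. Away from $q'$, both assertions follow from compactness.

In (2), the bundle $\cN(-q')$ is globally generated of rank at least two. A general section therefore has no zeros, so $\nu$ has a simple zero at $q'$ and no other zero. Since $H^1(\cN(-q'))=0$, it is tangent to a family of curves through $q'$. The normal displacement of $\Gamma_\eta$ is $\eta\nu+O(\eta^2)$, and the error term also vanishes at $q'$. This gives the assertion.
\end{proof}

Let $F:\C\times P\to Y$ be a pointed tube with tip $q$, direction $\C v$ and exit $\Gamma$. Fix $q'\in\Gamma\setminus\{q\}$. Let $\Theta$ be the tube around $\Gamma$ with tip $q'$, with the affine coordinate chosen so that $\Theta(0,0)=q$. We use $(z,w)=\Theta^{-1}$ as coordinates on its image. Since $v\notin T_q\Gamma$, we have $dw(v)\ne0$. For large $T$ put
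\[
\Sigma_T=\Theta\bigl(\C\times w(F(\{|t|>T\}\times P))\bigr).
\]
This set is swept out by sliding the end of $F$ along $\Gamma$.

\begin{lem}\label{lem:move}
Let $K\subset\C\times P$ be a closed polydisc. For every sufficiently large $T$ there are good tubes $F'$ with tip $q'$ and direction $T_{q'}\Gamma$, defined near $K$ and arbitrarily close to $F$ on $K$, whose images lie in $F(\C\times P)\cup\Sigma_T$ and miss $\Gamma$.
\end{lem}

\begin{proof}
Choose $P_1\Subset P$ with $K\subset\C\times P_1$, and a linear function $x_1$ of $w$ with $dx_1(v)=1$. On the end of $F$, and on the far part of its model $\chi$, we have
\begin{equation}\label{eq:w}
w=t^{-m}(dw(v)+o(1)),\qquad x_1=t^{-m}(1+o(1)).
\end{equation}
On the open set $U$ where the coordinates $(z,w)$ are defined and $x_1\ne0$, consider the automorphisms
\[
\Psi_\eps(z,w)=(z+\eps/x_1(w),\ w).
\]
They tend to the identity locally uniformly as $\eps\to0$. We apply Lemma \ref{lem:glue} to
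\[
G_\eps=F\ \text{ on }\{|t|<T+1\}\times P_1,\qquad X_\eps=\Psi_\eps\circ F\ \text{ on }\{|t|>T\}\times P_1.
\]
Condition (i) is clear. For (ii), suppose that $F(x)=\Psi_\eps(F(x'))$. Then $F(x)$ and $F(x')$ have the same coordinate $w$. By \eqref{eq:w}, it satisfies $|w|\le\delta$ and $|x_1(w)|\ge c|w|$, where $\delta$ is small and $c>0$. Moreover, $F(x)$ lies in the compact set $F(\{|t|\le T+1\}\times\overline P_1)$, which misses $\Gamma$. These conditions confine $F(x)$ to a compact subset of $U$ independent of $\eps$. Hence $F(x')=\Psi_\eps^{-1}(F(x))$ is uniformly close to $F(x)$. Since $F$ is an open embedding, $x'$ is uniformly close to $x$.

Let $F'$ be the glued map for a small $\eps\ne0$. It approximates $F$ on $K$, and its image is as asserted. On the far part of $\Psi_\eps\circ\chi$ we have $z=\eps t^m(1+o(1))$ and $w\to0$. By \eqref{eq:cone}, $F'$ is a pointed tube with tip $q'$ and direction $T_{q'}\Gamma$. Its model is $\Psi_\eps\circ\chi$, with $\theta\circ\beta$ in the role of $\theta$.

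It remains to find an exit. In Lemma \ref{lem:avoid}(2), take $\nu$ such that $dw(\nu(q))$ and $dw(v)$ are linearly independent. If $\Gamma_\eta$ met $F(\C\times\overline P_1)$ for a sequence $\eta\to0$, the intersection points would tend to $q$. They would satisfy both \eqref{eq:w} and $w=\eta\,(dw(\nu(q))+o(1))$, which is impossible. So we can fix a small $\eta\ne0$, independently of $T$, for which $\Gamma_\eta$ misses $F(\C\times\overline P_1)$. For large $T$ it also misses $\Sigma_T$, by Lemma \ref{lem:avoid}(1). Thus $\Gamma_\eta$ is an exit for $F'$.
\end{proof}

The image of $F'$ accumulates at $q'$. To prove Proposition \ref{prop:reach}, it therefore suffices to approximate the given tube by one which has an exit meeting $V$.

\subsection{Finding an exit through a given open set}

A rational curve meeting $V$ may have to cross the given tube $F$. We shall replace $F$ by a tube which stays away from the old tip $q$, and then push the crossings of the curve close to $q$. This takes three lemmas. The first ensures that the sliding in Lemma \ref{lem:move} does not bring the new tube back into the old one.

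\begin{lem}\label{lem:separate}
Let $\chi$ be the model of a pointed tube with tip $q$ and direction $\C v$. Let $x=(x_1,x_2):(Y,q)\to(\C^2,0)$ be the germ of a holomorphic submersion with $dx_1(v)=1$. There are a nonconstant polynomial $p$ on $\C^{n-1}$ and a number $\mu>0$ with the following property. If sequences $(t,s)$ and $(\hat t,\hat s)$ in the domain of $\chi$ satisfy
\[
t,\hat t\to\infty,\qquad\hat s=O(1),\qquad p(s)\to\infty,\qquad|s|^\mu/t\to0,
\]
then eventually $x(\chi(t,s))\ne x(\chi(\hat t,\hat s))$.
\end{lem}

\begin{proof}
Put $\tau=1/t$ and $r(s)=A^{-1}(1+|s|)^{-M}$, with $A$ large. The functions $x_j\circ\chi$ are bounded, so they extend holomorphically to $\{|\tau|<r(s)\}$. Since the tube is pointed, we can write $x_1\circ\chi=\sigma^m$, where $\sigma$ is holomorphic and $|\sigma/\tau-1|<1/10$. By Rouch\'e's theorem, $(\sigma,s)$ are coordinates on a subdomain which contains $\{|\tau|<r(s)/3\}$ and is mapped onto $\{|\sigma|<r(s)/2\}$. Expand
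\[
x_2\circ\chi=\sum_{j\ge1}c_j(s)\sigma^j.
\]
Cauchy's estimates give $|c_j(s)|\le C(2/r(s))^j$, so $c_j$ is a polynomial of degree at most $Mj$. The $c_j$ are not all constant, because $x\circ\chi$ has rank two. Let $p=c_k$ be the first nonconstant one. Put $\varphi(\sigma)=\sum_{j<k}c_j\sigma^j$ and $\mu=M(k+1)$.

Suppose that the two values of $x\circ\chi$ agree along a subsequence. Let $\sigma$ now denote the coordinate of $(\hat t,\hat s)$. That of $(t,s)$ is $\omega\sigma$ with $\omega^m=1$, and we may assume that $\omega$ is constant. Comparing the values of $x_2$ gives
\[
\varphi(\sigma)-\varphi(\omega\sigma)=\bigl(\omega^kp(s)-p(\hat s)+o(1)\bigr)\sigma^k.
\]
The right side is nonzero because $p(s)\to\infty$, and it is $o(|\sigma|^{k-1})$ because $p(s)\sigma\to0$. The left side is a fixed polynomial in $\sigma$ of degree less than $k$. This is a contradiction.
\end{proof}

The second lemma isolates the crossings that have to be pushed. For an integer $e\ge2$ put
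\[
B_e=\{s\in\C^{n-1}:|s|\le5,\ |s_2-s_1^e|\le2,\ |s_j|\le2\text{ for }j\ge3\}.
\]

\begin{lem}\label{lem:isolate}
Let $s$ be a holomorphic map from an open subset of $\P^1$ to $\C^{n-1}$. Suppose that $\{|s|\le5\}$ is compact and that $s_1$ is nonconstant on every component of the domain. For every large $e$ there is a compact smoothly bounded set $\Delta\subset\{|s|<5\}$, possibly empty, such that
\[
s^{-1}(B_e)\cap\{|s|\le4\}\subset\Int\Delta,\qquad s(\partial\Delta)\cap B_e=\emptyset.
\]
\end{lem}

\begin{proof}
It suffices to show that no component of the compact set $s^{-1}(B_e)$ meets both $\{|s|\le4\}$ and $\{|s|=5\}$. Indeed, $s^{-1}(B_e)$ is then a disjoint union of two compact sets, the first containing its points with $|s|\le4$ and the second those with $|s|=5$. We take for $\Delta$ a small neighborhood of the first.

Suppose that such a component exists for infinitely many $e$. On $B_e\cap\{|s|\ge4\}$ we have $|s|=|s_2|$ and $|s_1^e/s_2-1|\le1/2$. We thus obtain continua, with diameters bounded below, on which $4\le|s_2|\le5$ and this inequality holds. On them $|s_1|\to1$. Passing to a subsequence and to subcontinua, still with diameters bounded below, we may assume that they lie in a fixed small disc where $s_1$ and $s_2$ have logarithms.

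On each continuum, $e\log s_1-\log s_2$ takes values within $\log2$ of $2\pi i\mathbb Z$. By connectedness its oscillation is at most $2\log2$. Hence the oscillation of $\log s_1$ is $O(1/e)$. A Hausdorff limit is then a nondegenerate continuum on which $s_1$ is constant, contrary to the hypothesis.
\end{proof}

The third lemma does the pushing.

\begin{lem}\label{lem:lift}
Let $F$ be a flared tube with tip $q$. Let $f:\P^1\to Y$ be such that the degrees of $f^*T_Y$ are at least three, and let $\xi_0,\dots,\xi_3\in\P^1$ be distinct. Let $\Delta\subset\P^1\setminus\{\xi_0,\dots,\xi_3\}$ be a compact smoothly bounded set near which $f(\xi)=F(t(\xi),s(\xi))$. Given a compact set $E\subset\Int\Delta$ and numbers $T',\eps>0$, there is a holomorphic map $\tilde f:\P^1\to Y$ such that
\begin{enumerate}
\item $\tilde f(\xi_i)=f(\xi_i)$ for all $i$, and $\tilde f$ is $\eps$-close to $f$ on $\P^1\setminus\Int\Delta$, and
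\item for $\xi\in\Int\Delta$, either $\tilde f(\xi)=q$ or $\tilde f(\xi)=F(\tilde t,\tilde s)$, where $|\tilde s-s(\xi)|<\eps$, and where $|\tilde t|>T'$ if $\xi\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\Delta\ne\emptyset$. By Ahlfors' theorem \cite{Ahl}, applied to each component, there is a proper holomorphic map $g$ from $\Int\Delta$ to the unit disc. Choose $0<\rho<\rho'<1$ with $|g|<\rho$ on $E$. Cover $\P^1$ by $U_1=\P^1\setminus\{|g|\le\rho'\}$ and $U_2=\Int\Delta$.

The set $\overline U_1$ omits a point of $\P^1$. The tubular neighborhood theorem, applied to the graph of $f$, therefore gives a holomorphic map $\Phi(\xi,h)\in Y$, defined for $\xi$ near $\overline U_1$ and small $h\in\C^n$, with $\Phi(\xi,0)=f(\xi)$ and $\partial_h\Phi(\xi,0)$ invertible. Consider bounded holomorphic maps $h:U_1\to\C^n$ vanishing at the $\xi_i$, and bounded holomorphic maps $a:U_2\to\C^n$. For small $h$ put
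\[
\Lambda(h,a)=F^{-1}\circ\Phi(\cdot,h)-F^{-1}\circ f-a\qquad\text{on }U_1\cap U_2.
\]
This is a holomorphic map between open subsets of Banach spaces of bounded holomorphic maps, and $\Lambda(0,0)=0$.

Its derivative at the origin is the \v{C}ech differential of $f^*T_Y(-\sum\xi_i)$ for our cover. This bundle has $H^1=0$, so every bounded section on $U_1\cap U_2$ is a difference of sections on $U_1$ and $U_2$. These are bounded too, since $\partial U_1\subset U_2$ and $\partial U_2\subset U_1$. Hence the derivative is surjective, and $\Lambda$ is open at the origin by the Lyusternik--Graves theorem.

The functions $(\rho/g)^N$ tend to zero uniformly on $U_1\cap U_2$ as $N\to\infty$. So we can solve $\Lambda(h,a)=((\rho/g)^N,0)$ with $(h,a)\to0$. Define
\[
\tilde f=\Phi(\cdot,h)\ \text{ on }U_1,\qquad
\tilde f=F\bigl((t+(\rho/g)^N,\,s)+a\bigr)\ \text{ on }U_2.
\]
The second formula extends holomorphically across the zeros of $g$, with value $q$. Since $|\rho/g|>1$ on $E$, both assertions hold for large $N$.
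\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reach}]
Let $F:\C\times P\to Y$ be a good tube with model $\chi$, tip $q$, direction $\C v$ and exit $\Gamma$. Let $K$ be a closed polydisc in its domain. By Corollary \ref{cor:enlarge} for good tubes and a rescaling of the $s_j$, we may assume that
\[
K\subset\C\times\{|s|<1\},\qquad\{|s|\le6\}\subset P.
\]
We may also assume that the image of $F$ misses $V$.

\smallskip
{\it Step 1: choice of a curve.} Fix $q'\in\Gamma\setminus\{q\}$ and the coordinates $(z,w)$ of Lemma \ref{lem:move}. Choose independent linear functions $x_1,x_2$ of $w$ with $dx_1(v)=1$. This is possible because $n\ge3$. Let $p$ and $\mu$ be given by Lemma \ref{lem:separate}.

Choose distinct points $y_1,y_2,y_3\in V\setminus\Gamma$ as in Remark \ref{rem:facts}(4). By parts (2) and (3) of that remark, there is a map $f:\P^1\to Y$, with all degrees of $f^*T_Y$ at least three, such that
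\[
f(\xi_0)=q',\quad f(\xi_i)=y_i\ (i=1,2,3),\quad f^{-1}(\Gamma)=\{\xi_0\},\quad f'(\xi_0)\notin T_{q'}\Gamma.
\]
On the preimage of $F(\C\times P)$ write $f(\xi)=F(t(\xi),s(\xi))$. This preimage contains none of the $\xi_i$. Since $f$ misses $q$, the set $\{\xi:|s(\xi)|\le5\}$ is compact. For the same reason $s(\xi)$ is nonconstant on every component, since otherwise $f(\P^1)$ would be one of the compact curves $F(\C\times\{s\})\cup\{q\}$.

We now make a generic linear change of the variables $s$, arbitrarily close to the identity, and shrink $P$ slightly. After this, $s_1(\xi)$ is nonconstant on every component, and $p$ contains the monomial $s_2^{\deg p}$. Fix a large $e$, and let $\Delta$ be given by Lemma \ref{lem:isolate}.

\smallskip
{\it Step 2: a tube which stays away from $q$.} Put
\[
H(t,s)=(t,s_1,s_2+s_1^e,s_3,\dots,s_{n-1}),
\]
and let $P^\sharp$ be the polydisc $\{|s_1|<2^{1/e},\ |s_j|<1\text{ for }j\ge2\}$. Then $H(\C\times P^\sharp)\subset\C\times(B_e\cap\{|s|\le3\})$. The map $F_1=F\circ H$ on $\C\times P^\sharp$ is a pointed tube with model $\chi\circ H$ and exit $\Gamma$. It is close to $F$ on $K$ because $e$ is large.

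Apply Lemma \ref{lem:exchange} to $F_1$, with a large $L>e\mu$. This gives a pointed tube $F_2$ with exit $\Gamma$. Next apply Lemma \ref{lem:move} to $F_2$, with a large $T$. This gives a pointed tube $F_3$ with tip $q'$ and direction $T_{q'}\Gamma$, close to $F$ on $K$. Shrink the domain of $F_3$ slightly, keeping $K$ inside it, and let $Z$ be the closure of its image. Then $q\notin Z$ and
\[
Z\setminus\{q'\}\subset Z_1\cup Z_2\cup Z_3,
\]
where $Z_1=F_1(\C\times P^\sharp)$, $Z_2=\chi(H(R_L))$ and $Z_3=\Sigma_T$. Here $R_L$ is formed with $P^\sharp$, and $\Sigma_T$ with $F_2$. We claim that the following hold if first $L$ and then $T$ are large enough:
\begin{enumerate}
\item[(a)] $f^{-1}(Z)\subset\Int\Delta\cup\{\xi_0\}$;
\item[(b)] $Z\cap F(\C\times\{|s|\le5\})\subset F(\C\times B_e)$.
\end{enumerate}

The choice of $\Delta$ gives $f^{-1}(Z_1)\subset\Int\Delta$. The set $Z_2$ shrinks to $q$ as $L\to\infty$, so $f$ misses it. By Lemma \ref{lem:avoid}(1), $f$ misses $Z_3$ for large $T$. This proves (a).

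We check (b) for each of the three sets. It is clear for $Z_1$. Suppose that a point $\chi(H(t,s))$ of $Z_2$ equals $F(\tilde t,\tilde s)$ with $|\tilde s|\le5$. For large $L$ the number $\tilde t$ is large, so $H(t,s)=\theta(\tilde t,\tilde s)=(\tilde t,\tilde s)+O(1/\tilde t)$. Since $|s_j|<1$ for $j\ge2$ and $e$ is fixed, this gives $\tilde s\in B_e$.

Finally, we show that $Z_3$ is disjoint from $F(\C\times\{|s|\le5\})$ for large $T$. Otherwise there are common points for a sequence $T\to\infty$. They tend to $q$, because the sets $\Sigma_T$ shrink to $\Gamma$ and $\Gamma$ is an exit for $F$. Thus they have the form $\chi(\hat t,\hat s)$, with $\hat t\to\infty$ and $\hat s$ bounded. By the definition of $\Sigma_T$ and Lemma \ref{lem:exchange}(2), each has the same coordinate $w$ as a point $\chi(t,s)$, where
\[
s_1\to\infty,\quad s_2=s_1^e+O(1),\quad s_j=O(1)\ (j\ge3),\quad|t|\ge|s_1|^L.
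\]
Here $p(s)\to\infty$ because $p$ contains $s_2^{\deg p}$, and $|s|^\mu/t\to0$ because $L>e\mu$. Since $x_1$ and $x_2$ are functions of $w$, this contradicts Lemma \ref{lem:separate}. Hence (b) holds.

\smallskip
{\it Step 3: an exit meeting $V$.} Since $Z$ is compact and $q\notin Z$, there is a number $T'$ such that $F(t,s)\notin Z$ whenever $|t|>T'$. Let $E\subset\Int\Delta$ be a compact neighborhood of $\Delta\cap s^{-1}(B_e)$. Apply Lemma \ref{lem:lift} to $F$ and $f$, with a small $\eps$.

The resulting map $\tilde f$ misses $Z$ on $E$ by the choice of $T'$. On $\Int\Delta\setminus E$, the values $s(\xi)$ stay at a positive distance from $B_e$ and from $\{|s|=5\}$. So $\tilde f$ misses $Z$ there by (b). By (a) and Lemma \ref{lem:avoid}(3), it meets $Z$ on $\P^1\setminus\Int\Delta$ only at $\xi_0$, and $\tilde f'(\xi_0)\notin T_{q'}\Gamma$.

The map $\tilde f$ passes through $y_1,y_2,y_3$, so the degrees of $\tilde f^*T_Y$ are at least two. By Remark \ref{rem:facts}(3), a general small deformation of $\tilde f$ with the same value at $\xi_0$ is an embedding. Its image has ample normal bundle and meets $V$. By Lemma \ref{lem:avoid}(3), it is an exit for $F_3$. Now Lemma \ref{lem:move} moves the tip of $F_3$ along this exit to a point of $V$. The resulting good tube is close to $F$ on $K$, and its image meets $V$.
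\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $n\le2$, then $Y$ is $\P^1$ or a rational surface, and it has a Zariski open subset isomorphic to $\C^n$.

Let $n\ge3$ and let $S\subset Y$ be finite. By Remark \ref{rem:facts}, $S$ lies on an embedded rational curve whose normal bundle has degrees at least two. Lemma \ref{lem:start}, with a tip outside $S$, gives a pointed tube $F_0$ around this curve. After its polydisc is shrunk, it has an exit by Lemma \ref{lem:avoid}(1) and (2). Choose a closed polydisc $K_0$ with $S\subset F_0(\Int K_0)$.

Let $V_1,V_2,\dots$ be a base of nonempty open subsets of $Y$. Suppose that a good tube $F_{k-1}$ has been constructed near a closed polydisc $K_{k-1}$. Apply Proposition \ref{prop:reach} with $V=V_k$. Then apply Corollary \ref{cor:enlarge} for good tubes, approximating on a closed polydisc which contains $K_{k-1}$ and a point $z_k$ mapped into $V_k$. We obtain a good tube $F_k$, as close to $F_{k-1}$ on $K_{k-1}$ as we wish, with $F_k(z_k)\in V_k$. It is defined near a closed polydisc $K_k\supset K_{k-1}\cup\{z_k\}$ whose radii are all at least $k$.

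As in the proof of Theorem \ref{thm:local}, sufficiently small errors make $F_k$ converge to an injective holomorphic map $F:\C^n\to Y$ with $S\subset F(\C^n)$ and $F(z_k)\in V_k$ for every $k$. Its image is a dense copy of $\C^n$.
\end{proof}

\section{Obstructions and complements: Proofs of Corollary \ref{cor:fano} and Theorem \ref{thm:log}}\label{sec:log}

\subsection{The volume obstruction}

The following is the familiar volume argument, combined with the characterization of uniruled manifolds in \cite{BDPP}.

\begin{prop}\label{prop:uniruled}
If a projective manifold $Y$ of dimension $n$ contains a copy of $\C^n$, then $K_Y$ is not pseudoeffective. Hence $Y$ is uniruled.
\end{prop}

\begin{proof}
Suppose that $K_Y$ has a singular metric with plurisubharmonic local weights $\varphi$. The local measures $e^\varphi|dz_1\wedge\dots\wedge dz_n|^2$ define a finite measure on $Y$. Its pullback by an injective holomorphic map $\C^n\to Y$ is finite as well. It has density $e^\psi$, where $\psi\not\equiv-\infty$ is plurisubharmonic on $\C^n$. This contradicts the sub-mean value inequality for $e^\psi$ on large balls. By \cite{BDPP}, a projective manifold whose canonical bundle is not pseudoeffective is uniruled.
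\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
Fano manifolds are rationally connected \cite{Cam,KMM}, so (1) implies (2) by Theorem \ref{thm:main}. Clearly (2) implies (3). Under our hypothesis, $K_Y$ is numerically a multiple of an ample class. If (3) holds, this multiple is negative by Proposition \ref{prop:uniruled}, which gives (1). The last statement follows from adjunction.
\end{proof}

\subsection{Tubes with tip on a hypersurface}

To avoid a hypersurface, we use a rational curve which meets it in one point, and we take that point as the tip. The existence of such curves, and the method of the next lemma, go back to Chen and Zhu \cite{CZ}. We include the proof.

\begin{lem}\label{lem:logcurve}
In the situation of Theorem \ref{thm:log}, there is an embedding $f:\P^1\to Y$ such that $f^{-1}(D)=\{\infty\}$ and the degrees of $f^*T_Y(-\log D)$ are at least two.
\end{lem}

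\begin{proof}
We first recall how maps with $f^*D=m\cdot\infty$ deform. Let $h$ be a local equation of $D$, and let $\tau=1/t$. The substitution $h=\tau^mh'$ modifies $\P^1\times Y$ to a smooth family over $\P^1$, and these maps form an open subset of its space of sections. The normal bundle of the section given by $f$ is $E_f=f^*T_Y(-\log D)$. So their deformations are unobstructed, with tangent space $H^0(E_f)$, when $H^1(E_f)=0$. This applies to any smooth divisor in a complex manifold.

Choose $g:\P^1\to D$ with $g^*T_D$ ample. The normal bundle $\cN_D$ of $D$ satisfies $g^*\cN_D=\cO(m)$ with $m>0$. A section vanishing only at $\infty$ gives a map $f_0$ to the total space of $\cN_D$. Taking the zero section as the divisor, we see that $E_{f_0}$ is the pullback of the Atiyah extension of $\cN_D$:
\[
0\to\cO\to E_{f_0}\to g^*T_D\to0.
\]
This sequence does not split, since its pullback by $dg$ is the Atiyah extension of $\cO(m)$. A quotient line bundle of $E_{f_0}$ of degree at most zero would either be a quotient of $g^*T_D$ or split the sequence. Hence $E_{f_0}$ is ample.

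The deformation to the normal cone is a smooth family of pairs over $\C$, with general fiber $(Y,D)$ and special fiber $(\cN_D,D)$. In its total space, the logarithmic tangent bundle along $f_0$ is an extension of $\cO$ by $E_{f_0}$. It has $H^1=0$, and the constant section of $\cO$ lifts to it. Thus $f_0$ deforms to a map $f:\P^1\to Y$ with $f^*D=m\cdot\infty$ and $E_f$ ample.

Composing with $t\mapsto t^2$ makes the degrees at least two. Then $H^1(E_f(-2))=0$, so the values of the corresponding section at two points, or its first jet at one point, can be moved freely. Since $n\ge3$, the usual dimension count shows that a general small deformation with the same contact at $\infty$ is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Let $\Gamma$ be the curve of Lemma \ref{lem:logcurve}, let $\Gamma\cap D=\{q\}$, and let $m$ be the order of contact. Choose coordinates $(\tau,y)$ at $q$ such that $\Gamma=\{y=0\}$, $\tau|_\Gamma=1/t$ and
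\[
D=\{y_1+h_0(\tau)=0\},
\]
where $h_0$ vanishes to order $m$ at $0$. Let $\cN'$ be the image of $T_Y(-\log D)|_\Gamma$ in the normal bundle of $\Gamma$. It equals the normal bundle away from $q$. Near $q$ it is generated by $\tau^{m-1}\partial_{y_1},\partial_{y_2},\dots,\partial_{y_{n-1}}$. As a quotient of $T_Y(-\log D)|_\Gamma$, it has degrees $a_i\ge2$.

Repeat the proof of Lemma \ref{lem:start} with frames adapted to a splitting of $\cN'$. In the coordinates $(\tau,y)$, the outer map and the model become
\[
(t,s)\mapsto\bigl(\tau,\ \eps J(\tau)\tau^as\bigr),\qquad\tau=1/t,
\]
where the columns of $J(\tau)$ are the chosen frame of $\cN'$ near $q$. This matrix is invertible for $\tau\ne0$, so the gluing is unchanged. Its first row is divisible by $\tau^{m-1}$, and hence $y_1=O(\eps|\tau|^{m+1}|s|)$. The quantity $|\tau s|$ is bounded on the domains of the outer map and of the model. Therefore $|y_1|<|h_0(\tau)|$ there for small $\eps$, and both maps miss $D$. The inner map also misses $D$ for small $\eps$, because it stays near a compact subset of $\Gamma\setminus\{q\}$.

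We thus obtain a flared tube in $W=Y\setminus D$. The proof of Theorem \ref{thm:local} now gives a copy of $\C^n$ in $W$. Finally, a smooth hypersurface of degree at most $n$ in $\P^n$ is Fano and has ample normal bundle, so the theorem applies to it.
\end{proof}

\begin{rem}
(1) If $D\subset\P^n$ is smooth of degree at least $n+2$, then every holomorphic map $\C^n\to\P^n\setminus D$ is degenerate \cite{CaG}. So for $n\ge3$ only the degree $n+1$ is left undecided. We also do not determine which uniruled manifolds, apart from the rationally connected ones, contain a copy of $\C^n$.

\noindent
(2) By Theorem \ref{thm:main}, a rationally connected projective manifold $Y$ of dimension $n\ge3$ has a finite atlas whose charts are dense copies of $\C^n$. Together with the criterion of \cite{ADGWX}, this recovers the Oka property of $Y$. By \cite{Kus}, it follows that every path component of the space of holomorphic maps from a Stein space to $Y$ contains a dense entire curve.
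\end{rem}

\end{document}
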